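\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\Proof}{\noindent\textbf{Proof.} }
\newcommand{\step}[1]{\medskip\noindent\textit{#1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\sd}{\mathbb{S}^2}
\newcommand{\hy}{\mathbb{H}^3}
\newcommand{\M}{\mathcal{M}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\inte}{\operatorname{int}}

\begin{document}
\title[The Alexandrov theorem near hyperbolic space]{The Alexandrov theorem in homogeneous 3-manifolds close to hyperbolic space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in the three-dimensional metric Lie groups close to hyperbolic space every compact connected embedded surface of constant mean curvature is a sphere. There is no restriction on the genus, the stability or the value of the mean curvature. A generic such space has no reflections and no totally umbilic surfaces. It follows that the isoperimetric domains of these spaces are balls, for all volumes.
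\end{abstract}

\maketitle

\section{Introduction}

Two classical theorems characterize round spheres among compact surfaces of constant mean curvature: Hopf's assumes genus zero and Alexandrov's assumes embeddedness. The first now holds in every homogeneous 3-manifold, by the work of Abresch and Rosenberg \cite{AR}, Daniel and Mira \cite{DM}, and Meeks, Mira, P\'erez and Ros \cite{MMPR1}. The second is much less understood. Meeks and P\'erez \cite{MP} conjectured that in a homogeneous manifold diffeomorphic to $\R^3$ a compact embedded surface of constant mean curvature must be a sphere.

This is known in $\R^3$ and $\hy$ \cite{Al}, in $\mathbb H^2\times\R$ \cite{HH}, and in $Sol$ and the other semidirect products defined by a diagonal matrix, see \cite{DM} and \cite{MP}. All these proofs use reflections in totally geodesic surfaces. Souam and Toubiana \cite{ST} showed that several of the model geometries do not even contain a totally umbilic surface, and Manzano and Souam \cite{MS} showed that this is the generic situation. As far as we know, the literature settles the conjecture in no space without reflections. Recently Espinar and Mira \cite{EM} proved it for weakly stable surfaces in the Heisenberg space, and Liu and Ma \cite{LM} found embedded tori of constant mean curvature in hemispheres of certain Berger spheres.

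Here we prove the Alexandrov theorem for an open set of non-unimodular metric Lie groups. Up to homothety these groups form a family $X(a,b)$, $a,b\ge0$, and $X(0,b)$ is isometric to $\hy$. Theorem \ref{main} covers a neighborhood of the half-line $a=0$, for all values of the mean curvature at once. When $0<a<1$ and $b>0$ there is no totally umbilic surface in $X(a,b)$, see \cite{MS}. The size of our neighborhood is not explicit, and the method does not reach the Heisenberg space or $\widetilde{\mathrm{PSL}_2(\R)}$.

The result does not follow from the hyperbolic case by compactness. No bound on the area, the genus or the curvature is available, so the surface might consist of many spheres joined by small necks. Moreover the spheres become arbitrarily large as the mean curvature tends to $1$, and on that scale $X(a,b)$ is no longer a small perturbation of $\hy$.

In section \ref{balls} we state the theorem and introduce the maximal inscribed balls of a domain. In section \ref{maxp} we prove that their centers satisfy a maximum principle, which is our substitute for reflection. It is related to the inscribed ball arguments of Andrews \cite{An} and Brendle \cite{Br}, to the study of the cut locus in \cite{HKS}, and to McCuan's spherical reflections \cite{Mc}. It locates an outermost part of the surface, which we then close up using the flux of a Killing field, in the sense of \cite{KKS}. Section \ref{away} does this when the mean curvature stays away from $1$. Section \ref{near} treats mean curvature close to $1$, by passing to a conformal metric on the sphere at infinity, in the spirit of Epstein \cite{Ep}. Section \ref{appl} gives the application to the isoperimetric problem.

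\section{Inscribed balls in $X(a,b)$}\label{balls}

The space $X=X(a,b)$ is $\R^2\times\R$ with the metric
\[
ds^2=|e^{-zA}dx|^2+dz^2,\qquad
A=\begin{pmatrix}1+a&-(1-a)b\\(1+a)b&1-a\end{pmatrix},
\]
which is left invariant for the product $(x,z)(x',z')=(x+e^{zA}x',z+z')$, see \cite{MP}. The fields $\partial_{x_1}$, $\partial_{x_2}$ and $A(x-\xi)+\partial_z$, $\xi\in\R^2$, are Killing fields and they span every tangent space.

\begin{thm}\label{main}
For every $b_0>0$ there is $a_0>0$ with the following property. If $a\le a_0$ and $b\le b_0$, then every compact connected embedded surface of constant mean curvature in $X(a,b)$ is a sphere.
\end{thm}

By \cite{MMPR1}, two spheres with the same constant mean curvature in a homogeneous 3-manifold are congruent. So the theorem determines the surface up to ambient isometries.

The case $a=0$ is classical. From now on $b\le b_0$ and $a>0$ is small, so that $X$ has negative curvature. The function $\Psi=-z$ has unit gradient and its level sets have shape operator $(A+A^t)/2$. Hence it is convex and satisfies
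\begin{equation}\label{convex}
\tfrac12\le|\nabla\Psi|\le2,\qquad
\Hess\Psi(v,v)\ge\tfrac14|v|^2\ \text{ whenever }\ |d\Psi(v)|\le\tfrac14|v|.
\end{equation}

Let $\Sigma$ be a surface as in the theorem. Let $\Omega$ be the compact domain it bounds, $N$ the outer normal and $H$ the mean curvature, taken positive on small spheres. Comparison with a plane $z=\mathrm{const}$ at the lowest point of $\Sigma$ gives $H>1$. We write $H=\coth R$.

We fix $r_1>0$. Unless otherwise stated, constants and the required smallness of $a$ depend only on $b_0$ and $r_1$. We write $\asymp$ for equality up to such a constant factor. The following construction of spheres is standard, compare \cite{Ye}.

\begin{lem}\label{family}
There is a smooth family of closed topological balls $B(c,r)$, $c\in X$, $0<r\le r_1$, permuted by the left translations, with the following properties.
\begin{enumerate}
\item $\partial B(c,r)$ has constant mean curvature $\coth r$.
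\item Fix $(c_0,r_0)$ and put $\delta=ar_0^2$. Take normal coordinates at $c_0$ and divide lengths by $r_0$. Call model metric the metric of curvature $-r_0^2$ written in normal coordinates. On bounded sets the metric differs from the model by $O(\delta)$. For $c$ bounded and $r\asymp r_0$, the surfaces $\partial B(c,r)$ differ by $O(\delta)$ from the model spheres with the same centers and radii. These estimates hold with any fixed number of derivatives, in the parameters too.
\item $B(c,r)$ grows with $r$, with positive normal speed. Given a unit vector at a point $p$, exactly one ball of each radius $r$ has it as outer normal at $p$, and this ball depends smoothly on the data. As $r$ increases, its boundary has positive normal speed except at $p$, where the speed has a zero with positive definite Hessian.
\end{enumerate}
\end{lem}

\Proof
In normal coordinates at the identity, with lengths divided by $r$, the metric is the model metric plus $ar^2$ times a tensor which is smooth in all variables up to $r=0$. The Jacobi operator of the model unit sphere is a multiple of $\Delta_{\sd}+2$. By the implicit function theorem, modulo first spherical harmonics, there is a radial graph $O(ar^2)$ close to this sphere whose mean curvature is $r\coth r+\langle v_0,v\rangle$, $v\in\sd$, for some vector $v_0$.

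For a Killing field $K$, the first variation formula gives $\int\langle v_0,v\rangle\langle K,N\rangle=0$ on this graph. The tangential component of $K$ is constant along a geodesic, so $\langle K,N\rangle=\langle K(0),v\rangle+O(ar^2)$ for the three fields of a fixed basis. Therefore $v_0=0$. Left translations now give (1) and (2).

Statement (3) is true in the model, where the last normal speed is $1-\langle v,v_p\rangle$ and $v_p$ is the direction of $p$. It persists under the perturbation (2), because tangency forces the speed to vanish at $p$ together with its gradient. \qed

\medskip
The word \emph{ball} will refer to this family. A ball contained in $\Omega$ is \emph{inscribed}, and its points on $\Sigma$ are its \emph{contact points}. At a contact point the second fundamental form of the ball is at least that of $\Sigma$. The contact is \emph{nondegenerate} if the difference is positive definite.

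For $p\in\Sigma$ let $B_p(r)=B(c_p(r),r)$ be the ball with outer normal $N(p)$ at $p$. We put
\[
\rho(p)=\max\{r\le r_1:\ B_p(r)\subset\Omega\},\qquad
d(c)=\max\{r\le r_1:\ B(c,r)\subset\Omega\}.
\]
By Lemma \ref{family}(3), an inscribed ball $B_p(r)$ with $r<r_1$ satisfies $r<\rho(p)$ if and only if $p$ is its only contact point and is nondegenerate. This is an open condition, while being inscribed is a closed one. So $\rho$ is continuous. The function $d$ is continuous too. The set of \emph{maximal balls} is
\[
\M=\{(c_p(\rho(p)),\rho(p)):\ p\in\Sigma,\ \rho(p)<r_1\}.
\]
It consists of the inscribed balls of radius less than $r_1$ which have a degenerate contact or more than one contact.

We end this section with the flux argument.

\begin{lem}\label{cap}
Let $\Gamma\subset\Sigma$ be a smooth simple closed curve, homologous to zero in $\Sigma$. Let $D$ be a compact disk bounded by $\Gamma$, with mean curvature $H$ for a normal $N_D$. Let $K$ be a Killing field, with flow $\F_\tau$, such that $\langle K,N_D\rangle>0$ on $D$ and $\langle K,N\rangle>0$ on $\Gamma$. Assume that $\F_{-\tau}(\Gamma)\subset\inte\Omega$ for $0<\tau\le\tau_0$ and that $\F_{-\tau_0}(D)\subset\inte\Omega$. Then $\F_{-\tau}(D)\subset\inte\Omega$ for $0<\tau\le\tau_0$, and $D\subset\Sigma$.
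\end{lem}

\Proof
Decrease $\tau$ from $\tau_0$. A first contact of $\F_{-\tau}(D)$ with $\Sigma$ at some $\tau>0$ would be interior and the normals would agree there. This contradicts the maximum principle. So the first assertion holds and $D\subset\Omega$.

Near $\Gamma$ the disk $D$ is a graph, along the flow of $K$, over one side of $\Gamma$ in $\Sigma$. Let $\Sigma'$ be the component of $\Sigma\setminus\Gamma$ on that side, and let $\nu'$ and $\nu_D$ be the inner conormals of $\Sigma'$ and $D$. Since $K$ is Killing, and in particular divergence free,
\[
\int_\Gamma\langle K,\nu'\rangle=2H\int_{\Sigma'}\langle K,N\rangle
=2H\int_D\langle K,N_D\rangle=\int_\Gamma\langle K,\nu_D\rangle .
\]
As $D$ lies below $\Sigma'$, we have $\langle K,\nu_D\rangle\le\langle K,\nu'\rangle$, with equality only where $\nu_D=\nu'$. Hence the two surfaces are tangent along $\Gamma$. The boundary and interior maximum principles give $D\subset\Sigma$. \qed

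\section{A maximum principle for the maximal balls}\label{maxp}

We consider smooth functions of the form
\[
\Phi(c,r)=\Psi(c)-g(r),\qquad g'(r)=\lambda(r)\sinh r>0,
\]
and we put $G(p,r)=\Phi(c_p(r),r)$. The first lemma is a form of the propagation of singularities for distance functions, compare \cite{AC}.

\begin{lem}\label{contact}
If $(c_0,r_0)$ is a local maximum of $\Phi$ on $\M$, then $\partial_rG(p,r_0)\le0$ for some contact point $p$ of $B(c_0,r_0)$.
\end{lem}

\Proof
Suppose not, and work in a chart around $c_0$. Let $V_0$ be the convex hull of the vectors $c_p'(r_0)$, where $p$ runs over the contact points. For $v\in V_0$ we have $d\Psi(v)>g'(r_0)$. Moreover the variation $(v,1)$ of the ball has nonnegative normal speed everywhere, so that $d(c_0+\eta v)\le r_0+\eta+o(\eta)$ as $\eta\downarrow0$. Hence there is a compact convex neighborhood $V$ of $V_0$ such that
\[
\Phi(c,d(c))>\Phi(c_0,r_0)\qquad\text{for } c=c_0+\eta v,\ v\in V,
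\]
if $\eta>0$ is small. These balls $B(c,d(c))$ are therefore not maximal. Each has a single contact point $p(c)$, which depends continuously on $c$ and approaches the contact set of $B(c_0,r_0)$ as $\eta\to0$. For small $\eta$ the map
\[
v\mapsto\eta^{-1}\bigl(c-c_{p(c)}(d(c)-\eta)\bigr)
\]
sends $V$ into itself, and by Brouwer's theorem it has a fixed point. For this point $B_{p(c)}(d(c)-\eta)$ is inscribed, touches $\Sigma$ and has center $c_0$. So it is $B(c_0,r_0)$. But it is not maximal, which is a contradiction. \qed

\begin{prop}\label{max}
Put $m(r)=2r(\coth r-\coth R)$. There is a constant $C_1$ such that the following holds for $a$ small. Let $(c_0,r_0)\in\M$ with $r_0<R$. Assume that $\Psi$ satisfies \eqref{convex} at $c_0$ and that at $r_0$
\begin{equation}\label{lambda}
C_1a\le\lambda\le\frac1{8\cosh r},\qquad -\lambda'\ge\frac{C_1a}{m}.
\end{equation}
Then $(c_0,r_0)$ is not a local maximum of $\Phi$ on $\M$.
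\end{prop}

\Proof
Assume it is, and normalize $\Phi(c_0,r_0)=0$. Let $p_1$ be a contact point given by Lemma \ref{contact}. Since $\rho$ is continuous,
\begin{equation}\label{below}
G(p,\rho(p))\le0\qquad\text{for $p$ near $p_1$.}
\end{equation}

\step{Step 1. Coordinates.}
We divide lengths and $\Phi$ by $r_0$, as in Lemma \ref{family}(2). We write $\delta=ar_0^2$, $m=m(r_0)$, $t=2r_0\coth r_0$ and $\kappa=g'(r_0)\le1/8$.

Choose conformal coordinates $(x,y)\in\R^2\times\R$ for the model metric, extending a stereographic projection of the model unit sphere, in which the model unit ball is $\{y\le0\}$. At most two contact points will be used, and we take the pole at angular distance at least $\pi/2$ from both. The model metric becomes $F^{-2}(|dx|^2+dy^2)$, where
\[
F=f(x)-\tfrac t2y+f_2y^2,\qquad f(x)=f_0+f_2|x|^2,\qquad f_0\asymp f_2\asymp1.
\]
The nearby model spheres are $y=s_0+s_1x_1+s_2x_2+s_3(|x|^2+y^2)$. Through their centers and radii, we use $s\in\R^4$ as coordinates for $(c,r)$.

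After changing the coordinates $(x,y)$ by $O(\delta)$, the true balls are locally $\{y\le\varphi(x,s)\}$ with $\varphi(x,0)=0$. Put $L_s(x)=\partial_s\varphi(x,0)s$. With all the derivatives in $x$ that we need,
\begin{equation}\label{L}
L_s(x)=s_0+s_1x_1+s_2x_2+s_3|x|^2+O(\delta|s|),\qquad \partial_s^2\varphi(x,0)=O(\delta).
\end{equation}
Write the tangent vector $s$ as $(\dot c,\dot r)$, and let $v(x)$ be the unit vector at $c_0$ pointing to $(x,0)$. Then also
\begin{equation}\label{speed}
L_s(x)=f(x)\bigl(\dot r+\langle\dot c,v(x)\rangle\bigr)+O(\delta|s|).
\end{equation}
Let $x^1$ be the coordinate of $p_1$. It follows that
\begin{equation}\label{norm}
|\dot r|\le2|\dot c|\quad\text{and}\quad|s|\le C(|DL_s(x^1)|+|\dot r|)\qquad\text{if } L_s(x^1)=0.
\end{equation}

Near a contact point $\Sigma$ is the graph of a function $u\ge0$. In the model, twice the mean curvature of a graph is
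\begin{equation}\label{op}
t-(f\Delta u-2Df\cdot Du+u\Delta f)+\tfrac t2(u\Delta u-|Du|^2)+\cdots,
\end{equation}
where the omitted terms are at least cubic and at most linear in $D^2u$. The true operator is quasilinear, its coefficients differ from these by $O(\delta)$, and its value on $u=0$ is exactly $t$. So at a contact point
\begin{equation}\label{trace}
\tr\bigl(\Theta(x)D^2u\bigr)=m,\qquad\text{where }\ \Theta=fI+O(\delta).
\end{equation}

Let $\Phi''$ be the Hessian of $\Phi$ at $0$ in the coordinates $s$. The spheres of $\hy$ form an open set of de Sitter space, with metric $(|dc|^2-dr^2)/\sinh^2r$. The chart $s$ is a central projection onto a tangent space, so its Christoffel symbols vanish at $0$. Before rescaling, the de Sitter Hessian of $\Phi$ on $\ker d\Phi$ is
\[
\Hess\Psi(\dot c,\dot c)-g''\dot r^2-g'\coth r\,(|\dot c|^2-\dot r^2)
=\Hess\Psi(\dot c,\dot c)-\lambda\cosh r\,|\dot c|^2-\lambda'\sinh r\,\dot r^2 .
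\]
Rescaling multiplies this by $r_0$, and passing from the model Hessian of $\Psi$ to the true one costs $O(\delta)$. On the plane
\[
T=\{s:\ d\Phi(s)=0,\ L_s(x^1)=0\}
\]
we have $|d\Psi(\dot c)|=\kappa|\dot r|\le|\dot c|/4$. Hence, given any constant $\Lambda$, conditions \eqref{convex} and \eqref{lambda} with $C_1$ large and $a$ small give
\begin{equation}\label{slack}
\kappa\ge\Lambda\delta,\qquad
\Phi''(s)\ge\Lambda\delta\Bigl(|s|^2+\frac{\dot r^2}m\Bigr)\quad\text{for } s\in T.
\end{equation}
The constants below do not depend on $\Lambda$. We show that \eqref{slack} is impossible for $\Lambda$ large.

\step{Step 2. The contact $p_1$ is degenerate, or $\partial_rG(p_1,r_0)=0$.}
We take the pole antipodal to $p_1$, so that $x^1=0$. After a linear change of $x$ of size $O(\delta)$, the matrix $\Theta(0)$ is scalar. Subscripts on $u$ and $L$ will denote derivatives at $x=0$. By \eqref{L} there are bounded coefficients $\alpha$, $\omega=(\omega_1,\omega_2)$ and $\gamma$ with
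\[
d\Phi(s)=\alpha L_s(0)+\omega\cdot DL_s(0)-\gamma(L_s)_{11}.
\]
By Lemma \ref{family}(3), $\gamma$ has the sign of $-\partial_rG(p_1,r_0)$, so $\gamma\ge0$. Applying this formula to $(\dot c,\dot r)=(0,1)$ gives
\begin{equation}\label{kappa}
\alpha f_0-2\gamma f_2=-\kappa+O(\delta).
\end{equation}

We claim that, after a rotation, $D^2u(0)=\operatorname{diag}(0,w)$ with $w\asymp m$, and that there is a smooth curve $s(\tau)$ of balls tangent to $\Sigma$ over $x=(0,\tau)$, with $s(0)=0$ and $\Phi(s(\tau))\le0$.

If $\gamma>0$ the contact is degenerate, and \eqref{trace} gives the form of $D^2u(0)$. We determine the radius of $s(\tau)$ by requiring that $\partial_{x_1}^2(u-\varphi)$ vanish at the point of tangency. This radius is at least the value of $\rho$ at that point. As $G$ decreases in $r$, \eqref{below} gives $\Phi(s(\tau))\le0$.

If $\gamma=0$, the velocity $n$ of $r\mapsto B_{p_1}(r)$ lies in $T$, and $\partial_r^2G=\Phi''(n)+O(\delta|n|^2)>0$. So the minimum of $G(p,\cdot)$ near $r_0$ is a smooth function of $p$, and by \eqref{below} it has a maximum at $p_1$. Its gradient there is $D^2u(0)\omega$. Now $\omega\ne0$: otherwise $d\Phi$ would be a multiple of $L_s(0)$, which by \eqref{speed} contradicts $\kappa\le|\nabla\Psi|/4$. Thus $D^2u(0)$ has the stated form and $\omega_2=0$. We let $s(\tau)$ realize the minimum. This proves the claim.

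Put $q=u_{112}$. Since $u\ge0$, we have $u_{111}=0$ and $u_{1111}\ge3q^2/w$. We differentiate the mean curvature equation once in each direction, and twice in $x_1$. By \eqref{op} we get
\begin{gather*}
u_{122}=O(\delta w),\qquad u_{222}=-q+O(\delta w),\\
u_{1111}+u_{1122}=-2f_2w/f_0+O(\delta(w+|q|)).
\end{gather*}
Let $s'$ and $s''$ be the derivatives of $s(\tau)$ at $0$, and put $L'=L_{s'}$ and $L''=L_{s''}$. Note that $s'\in T$. Denote by $E$ any quantity which is $O(\delta(|s'|+|s'|^2))$. Differentiating the tangency conditions and using \eqref{L}, we find $DL'(0)=(0,w)$ and
\[
L''(0)=-w+E,\qquad L''_1=u_{122}+E,\qquad L''_2=u_{222}-2L'_{11}+E.
\]
If $\gamma>0$, the condition defining the radius gives in addition $L'_{11}=q$ and $L''_{11}=u_{1122}+E$, and $d\Phi(s')=0$ reads $\omega_2w=\gamma q$. In both cases we obtain, using \eqref{kappa},
\[
0\ge\Phi''(s')+d\Phi(s'')
=\Phi''(s')+\frac{\kappa w}{f_0}+\gamma\Bigl(u_{1111}-\frac{3q^2}w\Bigr)+E.
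\]
By \eqref{norm}, $|E|\le C\delta(m+\dot r^2/m+|s'|^2)$, where $\dot r$ refers to $s'$. This contradicts \eqref{slack} for $\Lambda$ large.

\step{Step 3. The contact $p_1$ is nondegenerate and $\partial_rG(p_1,r_0)<0$.}
As the ball is maximal it has a second contact point, with coordinate $x^2$. Put $\ell=|x^1-x^2|$, $W_i=D^2u(x^i)$ and $\eta_i(s)=DL_s(x^i)$. The minimum $\psi(s)$ of $u-\varphi(\cdot,s)$ near $x^1$ is a smooth function, and
\[
\psi(s)=-\varphi(x^1,s)-\tfrac12W_1^{-1}(\eta_1,\eta_1)+o(|s|^2).
\]
The set $Z=\{\psi=\Phi=0\}$ is a surface with tangent plane $T$. It consists of balls $B_p(r)$ with $G(p,r)=0$. By \eqref{below} they satisfy $r\le\rho(p)$, so they are inscribed. Thus $u(x)\ge\varphi(x,s)$ for $s\in Z$ and $x$ near $x^2$. In particular $L_s(x^2)=0$ on $T$, so that
\[
d\Phi(s)=\alpha_1L_s(x^1)-\alpha_2L_s(x^2).
\]
Testing on the velocity of $r\mapsto B_{p_1}(r)$ shows that $\alpha_2>0$. By Lemma \ref{family}(3), the maps $\eta_i:T\to\R^2$ are isomorphisms.

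The linear forms $L_s(x^1)$ and $(L_s(x^2)-L_s(x^1))/\ell$ are uniformly independent. Hence $|\alpha_1-\alpha_2|+\alpha_2\ell\le C$. With $\beta_i=\alpha_if(x^i)$, formula \eqref{speed} then gives
\[
\beta_2-\beta_1=\kappa+O(\delta),\qquad
\beta_1v(x^1)-\beta_2v(x^2)=\nabla\Psi+O(\delta).
\]
So $\beta_2|v(x^1)-v(x^2)|\ge1/3$, and therefore $\beta_1\asymp\beta_2\asymp1/\ell$.

The function $\alpha_2(u(x)-\varphi(x,s))-\alpha_1\psi(s)-\Phi(s)$ is critical at $(x^2,0)$ and nonnegative for $s\in Z$. Its Hessian is therefore nonnegative on $\R^2\times T$. This forces $W_2>0$. Define positive definite forms on $T$ by
\[
A_i=\alpha_iW_i^{-1}(\eta_i,\eta_i),\qquad Q_i=\alpha_i\Theta(x^i)(\eta_i,\eta_i).
\]
We minimize the Hessian over the factor $\R^2$. Since $\alpha_1\partial_s^2\varphi(x^1,0)-\alpha_2\partial_s^2\varphi(x^2,0)=O(\delta)$, we get from \eqref{slack}
\[
A_1-A_2\ge\Phi''-C\delta|s|^2\ge J,\qquad\text{where }\ J(s)=\Lambda\delta\,\dot r^2/m .
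\]
With $P=A_1^{-1}$ this implies $A_2^{-1}\ge P+PJP$. By \eqref{trace}, $\tr(A_i^{-1}Q_i)=m$ for $i=1,2$. Consequently
\begin{equation}\label{two}
\tr\bigl(P(Q_1-Q_2)\bigr)\ge\tr(PJPQ_2).
\end{equation}

We now compare $Q_1$ and $Q_2$. For $s\in T$ the function $L_s$ vanishes at $x^1$ and $x^2$. By \eqref{L}, its traceless Hessian and its third derivatives are $O(\delta|s|)$. Taylor's formula gives $\ell|s|\le C|\eta_1|$, and shows that $\eta_2$ differs by $O(\delta\ell|s|)$ from the reflection of $\eta_1$ in the line orthogonal to $x^1-x^2$. Also $|\eta_1-\eta_2|\le C\ell|s|$, and $\Theta/f-I=O(\delta)$ in $C^1$. Therefore $Q_2\asymp Q_1\asymp|\eta_1|^2/\ell$ and, using \eqref{norm} and \eqref{slack},
\[
Q_1-Q_2=-\kappa|\eta_1|^2+O(\delta|s||\eta_1|)\le-\frac\kappa2|\eta_1|^2+C\delta|\eta_1||\dot r| .
\]
Take a basis of $T$ which is orthonormal for $A_1$ and diagonalizes $Q_1$, and let $\sum$ denote summation over it. Since $\tr(PQ_1)=m$, we have $\sum|\eta_1|^2\asymp\ell m$. Inequality \eqref{two} now yields
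\[
\frac{\kappa\ell m}C\le\sum\Bigl(C\delta|\eta_1||\dot r|-\frac{\Lambda\delta}{C\ell m}|\eta_1|^2\dot r^2\Bigr)\le\frac{C'\delta\ell m}\Lambda .
\]
This contradicts \eqref{slack} for $\Lambda$ large. \qed

\section{Unicity for mean curvature bounded away from 1}\label{away}

\begin{prop}\label{bounded}
If $a$ is small, depending on $b_0$ and $r_1$, and if $R\le r_1$, then $\Sigma$ is a sphere.
\end{prop}

\Proof
If $\rho(p)\ge R$ for some $p$, then $\Sigma=\partial B_p(R)$ by the maximum principle. So we assume that $\rho<R$. Then $\M$ is compact and nonempty. Let $\Psi=-z$. By convexity and \eqref{convex}, there is $k_1>0$ with $16k_1r_1\le1$ such that
\begin{equation}\label{gain}
\Psi(\exp_c(rv/2))\ge\Psi(c)+k_1r^2
\qquad\text{if } r\le r_1,\ |v|=1,\ dz(v)\le4k_1r.
\end{equation}
Fix $\lambda_0>0$ such that $8\lambda_0\cosh r_1\le1$ and $\lambda_0\sinh r\le k_1r$ for $r\le r_1$. We take
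\[
\lambda(r)=\lambda_0-C_2aR\log\frac{(1+\sigma)R}{(1+\sigma)R-r},
\]
where $\sigma>0$ is determined by $\lambda(R)=\lambda_0/2$. Thus $\sigma\le2\exp(-\lambda_0/(2C_2aR))$. As $m(r)\asymp(R-r)/R$, we can fix $C_2$ so that \eqref{lambda} holds for $r\le(1-\sigma)R$.

Let $(c_0,r_0)$ be a maximum of $\Phi$ on $\M$. By Proposition \ref{max}, $r_0>(1-\sigma)R$. Put $\varepsilon=r_0$. Then
\begin{equation}\label{tiny}
m=m(r_0)\le Ce^{-1/(Ca\varepsilon)}.
\end{equation}
We again divide lengths by $r_0$, and we note that $\delta=a\varepsilon^2$ is small compared with $\varepsilon$. On $S=\partial B(c_0,r_0)$ let $\zeta=dz(v)$, where $v$ is the direction of the point seen from $c_0$, as a unit vector for the original metric. At a contact point $\partial_rG=\zeta-g'(r_0)+O(\delta)$. So Lemma \ref{contact} gives a contact point $p_1$ with $\zeta(p_1)\le2k_1\varepsilon$.

\medskip
\noindent\textbf{Claim.} $\Sigma$ contains the normal graph over $S^-=\{\zeta\le3k_1\varepsilon\}$ of a function $u\ge0$ with $\|u\|_{C^3}\le\mu:=e^{C/\varepsilon}m$. The points between $S^-$ and this graph belong to $\Omega$, and those strictly below the graph are interior.

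\medskip
Let $U$ be the set of $p\in\Sigma$ such that $(p,N(p))$ is within $k_2\varepsilon$ of the outer normal of $S$ at some point with $\zeta\le4k_1\varepsilon$. If $k_2$ is small, \eqref{gain} and the monotonicity of $g$ give $G(p,r_0/2)>\Phi(c_0,r_0)$ on $U$. So $\rho\ne r_0/2$ on $U$, and $\rho>r_0/2$ on the component $U_1$ containing $p_1$. The principal curvatures on $U_1$ are therefore bounded above. As their sum is $2r_0\coth R$, they are bounded.

Consider a point of $U_1$ lying over $S^-$, at which the height and the slope of $\Sigma$ over $S$ are small compared with $\varepsilon$. Around it $U_1$ contains the graph of a function $u\ge0$, bounded in $C^2$, over a disk of radius $\varepsilon/C$. This function solves a uniformly elliptic linear equation with bounded coefficients and right hand side $m$. Let $u_0$ be its value at the center. The Harnack inequality and the interior estimates give
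\[
u\le C(u_0+m),\qquad\|u\|_{C^3}\le C\varepsilon^{-3}(u_0+m)
\]
on the disk of half the radius. Starting from $p_1$, where $u=0$, we reach any point of $S^-$ in $C/\varepsilon$ such steps. The smallness condition is preserved, because by \eqref{tiny}
\begin{equation}\label{mu}
\mu/\varepsilon^n\to0\quad\text{as } a\to0,\text{ uniformly in }\varepsilon\le r_1,\text{ for every } n.
\end{equation}
Finally, for each point $p$ so obtained, the inscribed ball $B_p(r_0/2)$ contains in its interior the normal segment from $S$ to $p$, except for $p$. So $p$ is the first point of $\Sigma$ on that normal, and the local graphs agree. This proves the claim.

Let $S^+=\{\zeta\ge k_1\varepsilon\}$. The Jacobi operator of $S$ is $O(\delta)$ close to a multiple of $\Delta_{\sd}+2$. So its first Dirichlet eigenvalue on $S^+$ is at least $\varepsilon/C$, and its inverse between the Schauder spaces has norm at most $C/\varepsilon$. By \eqref{mu} and the contraction principle, there is a normal graph $D$ over $S^+$, of norm at most $C\mu/\varepsilon$ in $C^2$, which has mean curvature $H$ and boundary values $u$. Its boundary $\Gamma$ bounds a disk in $\Sigma$, namely the graph of $u$ over $\{\zeta\le k_1\varepsilon\}$.

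Let $K$ be the Killing field $A(x-\xi)+\partial_z$ with $K(c_0)=\partial_z$, rescaled to have unit length at $c_0$. Its normal component on $S^+$ is $\zeta+O(\delta)\ge k_1\varepsilon/2$. By the claim and \eqref{mu}, the hypotheses of Lemma \ref{cap} hold with $\tau_0=\sqrt\mu$: the curves $\F_{-\tau}(\Gamma)$ lie below the graph of $u$, and $\F_{-\tau_0}(D)$ lies inside $S$. Hence $D\subset\Sigma$, and $\Sigma$ is the union of two disks along $\Gamma$. \qed

\section{Unicity for mean curvature close to 1}\label{near}

We now complete the proof of Theorem \ref{main}. If it is false, there are surfaces $\Sigma_j\subset X_j=X(a_j,b_j)$ which are not spheres, with $a_j\to0$ and $b_j\to b$. By Proposition \ref{bounded}, $R_j\to\infty$. We view all the metrics on the same space $\R^2\times\R$. They converge to that of $\hy$, whose ideal boundary is $\sd=\R^2\cup\{\infty\}$.

For fixed $r_1$ and large $j$, the function $m$ has a positive lower bound $m_*$ on $]0,r_1]$. So $\lambda_j(r)=C_1a_j(1+(r_1-r)/m_*)$ satisfies \eqref{lambda} there, and it tends to $0$. By a diagonal argument we can choose $r_j\to\infty$ so slowly that:
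\begin{itemize}
\item the results of sections \ref{balls} and \ref{maxp} hold in $X_j$ with $2r_j<R_j$ in the role of $r_1$, and \eqref{lambda} holds on $]0,2r_j]$ for functions $g_j$ tending uniformly to $0$;
\item within distance $10r_j$ of the origin $O$, the metric and the balls differ from those of $\hy$ by $o(e^{-nr_j})$ in $C^n$, for every $n$, and $H_j-1=o(e^{-nr_j})$.
\end{itemize}

Suppose that $\rho>r_j$ on all of $\Sigma_j$. Then both principal curvatures are at most $1+o(1)$ and their sum exceeds $2$, so $\Sigma_j$ is strictly convex. A geodesic cannot reach a strictly convex boundary tangentially from inside. Hence the first exit points of the rays from an interior point form a sphere, which must be $\Sigma_j$. This is excluded.

So $\M_j\cap\{r\le r_j\}$ is nonempty, and it is compact. By Proposition \ref{max}, the maximum of $-z-g_j$ on it is attained at a ball of radius $r_j$. We move its center to $O$ by a left translation. Since $g_j$ increases,
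\begin{equation}\label{hull}
(O,r_j)\in\M_j,\qquad z(c)\ge0\ \text{ for all }(c,r)\in\M_j\text{ with } r\le r_j.
\end{equation}

Put $\pi_j(p)=c_p(r_j-2)$ and
\[
U_j=\{p\in\Sigma_j:\ \rho(p)\ge r_j-2,\ z(\pi_j(p))<-3\}.
\]
For $p\in U_j$ the centers $c_p(r)$, $r_j-2\le r\le r_j$, lie in $\{z<0\}$. So $\rho(p)>r_j$ by \eqref{hull}. It follows that $U_j$ is open and closed in $\{z\circ\pi_j<-3\}$. It follows too that $\pi_j$ is a diffeomorphism from $U_j$ onto the regular level surface
\[
Y_j=\{d_j=r_j-2\}\cap\{z<-3\}.
\]
On $U_j$ the principal curvatures have the form $1+2\vartheta e^{-2r_j}$ with $|\vartheta|\le1+o(1)$. By homogeneity and the formula for parallel surfaces in $\hy$, those of $Y_j$ are $(e^4+\vartheta)/(e^4-\vartheta)+o(1)$, uniformly. Thus $Y_j$ is strictly convex as boundary of $\{d_j>r_j-2\}$.

\step{Step 1. A limit on the sphere at infinity.}
We give the coordinates $(\theta,w)$ to the point at hyperbolic distance $r_j+w$ from $O$ in the direction $\theta\in\sd$. Let $\mathcal H_j[w]$ be the mean curvature in $X_j$ of the graph of a function $w(\theta)$. The formula for radial graphs in $\hy$ gives
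\begin{equation}\label{limop}
\tfrac12e^{2(r_j+w)}\bigl(\mathcal H_j[w]-H_j\bigr)\longrightarrow1-\Delta w,
\end{equation}
in the sense that the coefficients converge smoothly on bounded sets of jets. The sphere $\partial B(c,r_j+s)$ is a graph converging smoothly to that of $s+\log P(c,\cdot)$, locally uniformly in $(c,s)\in\hy\times\R$. Here $-\log P(\cdot,\theta)$ is the Busemann function of $\theta$ vanishing at $O$.

Let $(\theta,w_j(\theta))$ be the first point of $\Sigma_j$ on the hyperbolic ray of direction $\theta$. The function $w_j$ is lower semicontinuous. After passing to a subsequence, its epigraph converges to that of a lower semicontinuous function $w:\sd\to[0,\infty]$, and $\min w=0$. A smooth graph touching $w_j$ from below touches $\Sigma_j$ from inside, so its mean curvature at that point is at least $H_j$. By \eqref{limop}, $\Delta w\le1$ in the viscosity sense, and hence in the sense of potential theory. Thus $\nu=1-\Delta w$ is a nonnegative measure of mass $4\pi$ and, with chordal distances,
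\begin{equation}\label{riesz}
w(\theta)=-\frac1{2\pi}\int\log|\theta-\theta'|\,d\nu(\theta')+\mathrm{const}.
\end{equation}
Moreover $d_j-r_j$ converges locally uniformly to
\[
u(c)=\min_{\sd}\bigl(w-\log P(c,\cdot)\bigr).
\]
We need two properties of $u$.

(a) \emph{If $\{u\ge-2\}$ accumulates at $\xi\in\sd$, then $\nu(\{\xi\})\ge2\pi$.} Indeed, there are then disks of radius $\eta\to0$, converging to $\xi$, on which $w\ge\log(1/\eta)-C$. By \eqref{riesz}, the mean of $w$ on such a disk is at most $\frac{\nu(V)}{2\pi}\log(1/\eta)+C_V$, for any neighborhood $V$ of $\xi$. In particular there are at most two such points.

(b) \emph{The sets $\{u\ge s\}$ are convex.} Given two points of such a set, take a half-space model in which they lie on the vertical axis, at heights $y_1<y_2$. Adding the logarithm of the conformal factor turns $w$ into a superharmonic function on $\R^2$. For the point of the axis at height $y$, it turns $\log P$ into $\log\frac y{y^2+|x|^2}$. The superharmonic function is at least $s-\log(2|x|)$ on the circles $|x|=y_i$, hence on the annulus between them. So it dominates $s+\max_{y_1\le y\le y_2}\log\frac y{y^2+|x|^2}$ everywhere.

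\step{Step 2. The set $\{u\ge-1\}$ accumulates at some $\xi\in\R^2$.}
Let $\Psi$ be the signed hyperbolic distance to the plane $|x|^2+e^{2z}=e^4$, so that $\Psi(O)=2$. If the assertion fails, the set
\[
Q=\{\Psi\ge2\}\cap\bigl(\{z\ge0\}\cup\{u\ge-1\}\bigr)
\]
is compact. Maximize $\Psi-g_j$ over the balls of $\M_j$ centered in a fixed compact neighborhood of $Q$. These have radius at most $r_j+O(1)$, and they include $(O,r_j)$. By \eqref{hull}, the centers of the maximizers accumulate only in $Q$. So for large $j$ they are local maxima on $\M_j$, and $\Psi$ satisfies \eqref{convex} there. This contradicts Proposition \ref{max}.

\step{Step 3. Smooth convergence near $\xi$.}
By (a), $w(\xi)=\infty$. Choose an open disk $V\ni\xi$ containing no other atom of mass at least $2\pi$. Choose it so small that $z(c)<-4$ whenever $\log P(c,\theta)\ge w(\theta)$ for some $\theta\in V$. Let $\mathcal U$ be the set of $\theta\in\sd$ for which there is $c$ with
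\begin{equation}\label{reg}
u(c)=-2,\qquad z(c)<-3,\qquad w(\theta)=\log P(c,\theta)-2 .
\end{equation}

Given such $\theta$ and $c$, the function $d_j$ is smooth near $c$ by \eqref{hull}, with gradient of length $1+o(1)$. So there are $p_j\in U_j$ with $\pi_j(p_j)\to c$. The larger balls $B_{p_j}(r_j)$ are inscribed. Therefore any limit of the directions of $p_j$ is the only minimum point of $w-\log P(c,\cdot)$, and so it is $\theta$.

Near $p_j$ we write $\Sigma_j$ as a radial graph. At points of $U_j$ the inscribed tangent ball bounds its Hessian from below in terms of its 1-jet, and then \eqref{limop} bounds it from above. The same ball shows that the graph is that of $w_j$. The point $\pi_j$ is a function of the 1-jet, converging smoothly as $j\to\infty$. Hence the graph continues inside $U_j$ over a disk around $\theta$, whose radius can be taken uniform for $c$ in compact subsets of $\{z<-3\}$. On this disk $w_j\to w$ smoothly, by elliptic regularity, and $\Delta w=1$. The disk is contained in $\mathcal U$.

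So $\mathcal U$ is open. It is also closed in $V\setminus\{\xi\}$. Indeed, let $\theta_k\in\mathcal U$ converge to $\theta\in V\setminus\{\xi\}$, with corresponding points $c_k$, so that $z(c_k)<-4$. Since $P(c_k,\theta_k)\ge1$, an unbounded subsequence of $c_k$ would accumulate at $\theta$, against (a). So the $c_k$ are bounded and $\theta\in\mathcal U$.

Finally, by Step 2 and (a), there are points $c$ arbitrarily close to $\xi$ with $u(c)=-2$. The corresponding $\theta$ in \eqref{reg} has $P(c,\theta)\ge1$, so it lies in $V\setminus\{\xi\}$. We conclude that $V\setminus\{\xi\}\subset\mathcal U$. Thus $w_j\to w$ smoothly on compact subsets of $V\setminus\{\xi\}$, and $\nu|_V$ is an atom at $\xi$ of mass $2\pi\alpha$, with $1\le\alpha\le2$.

\step{Step 4. We have $\alpha=2$.}
Let $\Gamma_j\subset U_j$ be the graph of $w_j$ over a small circle $\Gamma$ around $\xi$. We first show that $\Gamma_j$ is contractible in $\Sigma_j$.

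By (b), the ray from $O$ to $\xi$ lies in $\{u\ge-1\}$. Fix a point $o$ on it at which $z<-4$ and the ray points downwards. Let $\mathcal C_j$ be the union of the open geodesic rays of $X_j$ leaving $o$ with $dz<0$. Since $z$ is concave, $\mathcal C_j\subset\{z<-4\}$. Each of these rays first leaves $\{d_j>r_j-2\}$ at a point of $Y_j$, and it does so transversally because $Y_j$ is strictly convex. The exit points form an open disk $Y_j'\subset Y_j$ which separates $\mathcal C_j$.

If $\Gamma$ is small, the points $c_p(r)$ with $p\in\Gamma_j$ and $r_j-2\le r\le r_j-1$ converge to points close to $\xi$. So they lie in $\mathcal C_j$ for large $j$. Go from $o$ to $c_p(r_j-1)$ along a geodesic, and then to $\pi_j(p)$ along $c_p$. By (b), this path stays in $\mathcal C_j\cap\{d_j>r_j-2\}$ except at its ends. Hence $\pi_j(p)\in Y_j'$. So $\pi_j(\Gamma_j)$ is contractible in $Y_j$, and $\Gamma_j$ is contractible in $U_j$.

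Consequently the flux of $K_j=A_j(x-\xi)+\partial_z$ along $\Gamma_j$ vanishes. We compute its limit. Near $\Gamma_j$ the surface is a graph $z=-r_j-\psi_j(x)$, and $\psi_j$ converges smoothly to
\[
\psi=w-\log(1+|x|^2)=-\alpha\log|x-\xi|+\text{a harmonic function on } V.
\]
For such graphs the functional $\mathrm{Area}-2H_j\mathrm{Vol}$ has the Lagrangian
\[
\mathcal L_j=e^{-2z}\Bigl(\sqrt{1+|e^{zA_j^t}D\psi_j|^2}-H_j\Bigr).
\]
The form $\mathcal L_j\,dx$ is invariant under $K_j$, and $\mathcal L_j$ converges to $\frac12|D\psi|^2$. Up to sign, the flux is the corresponding Noether integral. Let $n$ be the outer normal of $\Gamma$ in $\R^2$, and put $\chi=\lim A_j(x-\xi)$, which is $x-\xi$ plus a rotation field. In the limit we obtain
\[
0=\int_\Gamma\Bigl(\tfrac12|D\psi|^2\,\chi\cdot n-\partial_n\psi\,(1+\chi\cdot D\psi)\Bigr).
\]
As $\psi$ is harmonic, this integral does not depend on the radius of $\Gamma$. Letting the radius tend to $0$, we find that it equals $\pi\alpha(2-\alpha)$. So $\alpha=2$.

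\step{Step 5. Conclusion.}
All the mass of $\nu$ is now at $\xi$, so that $w=-2\log|\theta-\xi|+\mathrm{const}$. This function represents a horosphere centered at $\xi$. By \eqref{limop} and the implicit function theorem, $\Gamma_j$ bounds a radial graph $D_j$ of mean curvature $H_j$ over the disk bounded by $\Gamma$ which does not contain $\xi$. These graphs converge to that of $w$ in $C^2$.

In the coordinates $(\theta,w)$, the flow of $K_j$ converges smoothly to a flow which takes the graph of $w$ to that of $w+\tau$, and which contracts $\Gamma$ towards $\xi$ for $\tau<0$. By Step 3, the curves $\F_{-\tau}(\Gamma_j)$, $0<\tau\le1$, lie strictly below the graph of $w_j$ for large $j$. So does $\F_{-1}(D_j)$, by the convergence of the epigraphs. Lemma \ref{cap} shows that $D_j\subset\Sigma_j$ and that the region swept below $D_j$ is interior to $\Omega_j$.

In particular $w_j\to w$ in $C^2$ near the antipode of $\xi$. This is the only minimum point of $w$, and it is nondegenerate. Hence for large $j$ the ball $B(O,r_j)$ has a single contact point, which is nondegenerate. This contradicts $(O,r_j)\in\M_j$ and proves Theorem \ref{main}. \qed

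\section{An application}\label{appl}

Meeks and P\'erez \cite{MP} also conjectured that the isoperimetric domains of a homogeneous manifold diffeomorphic to $\R^3$ are topological balls. We obtain this for the spaces considered above.

\begin{thm}
Let $X(a,b)$ be as in Theorem \ref{main}. For every volume, each isoperimetric domain of $X(a,b)$ is a topological ball. Its boundary is the sphere of constant mean curvature $H$, unique up to ambient isometries, for some $H>1$.
\end{thm}

\Proof
In a homogeneous manifold diffeomorphic to $\R^3$, isoperimetric domains exist for every volume. They are compact, and their boundary is a smooth connected embedded surface of constant mean curvature, see \cite{MMPR2}. By Theorem \ref{main} this surface is a sphere, so it bounds a topological ball. The uniqueness of the sphere is proved in \cite{MMPR1}. \qed

\end{document}
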